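\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\p{\partial}
\def\ve{\varepsilon}
\def\ls{\lesssim}
\def\la{\lessapprox}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cJ{\mathcal J}
\def\cM{\mathcal M}
\def\cQ{\mathcal Q}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cX{\mathcal X}
\def\bA{\mathbf A}
\def\bB{\mathbf B}
\def\be{\mathbf e}
\def\bl{\mathbf l}
\def\bs{\mathbf s}
\def\sm{\mathsf m}
\def\sn{\mathsf n}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\w}[1]{\langle {#1} \rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
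\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Almost global solutions of one-dimensional Hamiltonian quasilinear Klein-Gordon equations with small non-localized initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a quasilinear Klein-Gordon equation on the real line with data of size $\ve$ in an unweighted Sobolev space, the solution is known to exist for a time of order $\ve^{-4}$ (Hou and Yin; Huang, Ifrim and Tataru). Ifrim and Tataru have conjectured the lifespan $\ve^{-8}$ for conservative one-dimensional dispersive equations. This is the time at which small solitons defeat the dispersive estimates. We prove that for every scalar quasilinear Klein-Gordon equation derived from a first order Lagrangian, and for every $M$, sufficiently smooth data of size $\ve$ give a solution which exists and remains of size $\ve$ up to time $\ve^{-M}$. Its energy spectrum is almost conserved on the same interval. We assume no spatial localization and no defocusing condition, and we exclude no value of the mass. The main tool is a partial balayage of the energy spectrum, whose evolution does not involve the self-interaction of solitons. It is combined with a normal form, an interaction Morawetz estimate and a good unknown.
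\end{abstract}

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{KG}
\left\{
\begin{aligned}
&\Box u+u=G_u-\p_t(G_{u_t})-\p_x(G_{u_x}),\qquad (t,x)\in[0,\infty)\times\R,\\
&(u,\p_tu)(0,x)=\ve(u_0,u_1)(x),
\end{aligned}
\right.
\end{equation}
where $u$ is real, $\Box=\p_t^2-\p_x^2$, and $G=G(u,u_t,u_x)$ is any smooth real function with $G=O(|(u,u_t,u_x)|^3)$ near the origin. This is the Euler-Lagrange equation of
\[
\mathcal L=\tfrac12(u_t^2-u_x^2-u^2)+G(u,u_t,u_x).
\]
Its nonlinearity is in general quadratic and quasilinear. Any positive mass reduces to mass one by scaling.

We prove the following two theorems.

\begin{theorem}\label{thm1}
For every integer $M\ge1$ there is $N_0=N_0(M)$ with the following property. For each integer $N\ge N_0$ there are $\ve_0,C>0$ such that, if $\ve\in(0,\ve_0)$ and
\begin{equation}\label{data}
\|u_0\|_{H^{N+1}(\R)}+\|u_1\|_{H^N(\R)}\le1,
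\end{equation}
then \eqref{KG} has a unique solution $u\in C([0,\ve^{-M}],H^{N+1})\cap C^1([0,\ve^{-M}],H^N)$, and
\begin{equation}\label{bound}
\sup_{0\le t\le\ve^{-M}}\big(\|u(t)\|_{H^{N+1}}+\|\p_tu(t)\|_{H^N}\big)\le C\ve .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
For the solution in Theorem \ref{thm1}, define the energy spectrum
\[
\cE(t,\xi)=\big|\w{\xi}\hat u(t,\xi)+i\p_t\hat u(t,\xi)\big|^2,\qquad \w\xi=\sqrt{1+\xi^2}.
\]
Then for all $\vartheta\in C^2(\R)$ with $|\vartheta|+|\vartheta'|+|\vartheta''|\le\w\xi^N$,
\begin{equation}\label{frozen}
\sup_{0\le t\le\ve^{-M}}\Big|\int_\R\vartheta(\xi)\big(\cE(t,\xi)-\cE(0,\xi)\big)d\xi\Big|\le C\ve^{12/5}.
\end{equation}
\end{theorem}

\begin{remark}
Under \eqref{data}, the best lifespan we know in the literature for the class \eqref{KG} is $c\ve^{-4}$. It is due to Hou and Yin \cite[Remark 1.2]{HY} and to Huang, Ifrim and Tataru \cite{HIT}. Those results need no Lagrangian and much less smoothness.
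\end{remark}

\begin{remark}
Ifrim and Tataru \cite{IT2} conjectured that one-dimensional dispersive flows with conservative cubic nonlinearity and data of size $\ve$ stay of that size for a time $\ve^{-8}$; see also \cite[Conjecture 2]{IPT}. The quadratic terms of \eqref{KG} are nonresonant, so the equation is effectively cubic. The case $M=8$ of Theorem \ref{thm1} confirms the conjecture for \eqref{KG} with smooth data. In \cite{IT2} the time $\ve^{-8}$ is expected to be sharp for generic focusing flows, which are not assumed to be Hamiltonian. Theorem \ref{thm1} shows that for the Hamiltonian equations \eqref{KG} no power of $\ve$ is a barrier.
\end{remark}

\begin{remark}
The class \eqref{KG} contains the nonlinear string on an elastic foundation, $u_{tt}-\p_x(\sigma(u_x))+u=0$, for every smooth $\sigma(s)=s+O(s^2)$. This includes the focusing case $\sigma(s)=s-s^3$. It also contains the sine-Gordon equation, whose small breathers show that the solutions need not decay. When $G=G(u)$, conservation of energy gives global existence, but it does not give \eqref{bound} or \eqref{frozen}.
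\end{remark}

\begin{remark}
We have not optimized $N_0(M)$ or the exponent $12/5$. The proof does not give global existence.
\end{remark}

We next review earlier work on small solutions of $\Box u+m^2u=F(u,\p u,\p^2u)$, where $F$ is at least quadratic.

\medskip
\noindent$\bullet$ Localized data on $\R^d$

\smallskip
Small solutions are global when $d\ge2$ \cite{Klainerman85,Shatah85,OTT96}. When $d=1$ they may blow up \cite{KT99}, and they are global under Delort's null condition \cite{Delort01,Stingo18}. Hou, Tao and Yin \cite{HTY} obtain almost global solutions in one dimension under weaker weighted assumptions on the data.

\medskip
\noindent$\bullet$ Data in unweighted Sobolev spaces on $\R^d$

\smallskip
Semilinear equations with a null condition were treated by Delort \cite{Delort97} and by Delort and Fang \cite{DF00}. For general quasilinear equations, \cite{HY} gives global existence for $d\ge3$, the lifespan $e^{c/\ve^2}$ for $d=2$, and $c\ve^{-4}$ for $d=1$. For one-dimensional cubic equations with phase rotation symmetry, Ifrim and Tataru proved global existence in the defocusing case \cite{IT1,IT3,IT4}. Without a sign condition they reached the time $\ve^{-8}$ for equations of Schr\"odinger type \cite{IT2,IT3}.

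\medskip
\noindent$\bullet$ Periodic data

\smallskip
On the circle, Hamiltonian equations have lifespan $\ve^{-M}$ for every $M$, provided the data are smooth enough and the mass lies outside an exceptional set. See \cite{Bourgain96,Bambusi03,BG06} for semilinear equations and Delort \cite{Delort12} for quasilinear ones. Those proofs remove all nontrivial resonances by the choice of the mass. On the line the spectrum is continuous and such resonances occur for every mass.

\medskip
We now describe the proof. Data of size $\ve$ can contain a soliton of height $\ve^2$ and width $\ve^{-2}$. For it, $\|u\|_{L^6([0,T]\times\R)}^6\approx\ve^{10}T$, which reaches the size $\ve^2$ of the energy at $T=\ve^{-8}$. To go further we avoid estimating the interaction of a soliton with itself.

After a normal form, the low frequencies are described by a function $\psi$ with spectrum $\mu_t=|\hat\psi(t)|^2$. A soliton is a peak of $\mu_t$ of height about $1$, while the total mass of $\mu_t$ is $O(\ve^2)$. We fix a level $\lambda$ with $\ve^2\ll\lambda\ll1$ and flatten all peaks to that level, keeping the mass and the barycentre of each flattened interval. The resulting density $\tilde\mu_t$ is the partial balayage of $\mu_t$. It is close to $\mu_t$ in a weak sense and satisfies
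\begin{equation}\label{intro:id}
\frac d{dt}\int\theta\,\tilde\mu_t\,d\xi=\int(\pi_t\theta)\,\p_t\mu_t\,d\xi ,
\end{equation}
where $\pi_t\theta$ is the linear interpolation of $\theta$ across the flattened intervals. The Hamiltonian structure implies that interactions among nearby frequencies conserve mass and momentum, so they are invisible to an affine test function. Hence the right side of \eqref{intro:id} involves only the flux through the points where $\pi_t\theta$ bends. At those points the maximal function of $\mu_t$ is $O(\lambda)$, and the flux is bounded by interactions of weak waves with different velocities.

We estimate these interactions by a Morawetz functional which is built by applying the balayage twice more. The bound at one level involves the same quantity at a slightly higher level, multiplied by a positive power of $\ve$. Finitely many iterations then beat the length $\ve^{-M}$ of the time interval. The high frequencies are treated separately. They travel almost at the speed of light, and the flux of the conserved energy through light rays controls their interaction with the rest of the solution.

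Several tools come from earlier work. Interaction Morawetz estimates originate in \cite{CKSTT}, and their one-dimensional bilinear form is in \cite{PV}. Their frequency localized and translated versions, and their use for non-localized data, are due to Ifrim and Tataru \cite{IT1,IT2}; bilinear norms averaged over translations appear in \cite{IPT}. The truncated normal form follows \cite{Bambusi03,BG06}. The weight in Section 3 is a variant of Alinhac's ghost weight \cite{Alinhac01}, and the good unknown plays the same role as in \cite{HY}. Partial balayage is a standard construction of potential theory \cite{GS94}. To our knowledge its use on the spectrum of a dispersive equation is new.

Section 2 fixes the notation and proves the properties of the balayage. Section 3 estimates the high frequencies. Section 4 contains the normal form and the flux estimate. Section 5 estimates the low frequencies and proves both theorems. Appendix A contains the multiplier estimates and Appendix B constructs the good unknown.

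\section{Preliminaries}

\subsection{Hamiltonian formulation and notation}

Put $q=u_x$, $p=u_t+G_{u_t}$ and $z=(u,q,p)^T$. Near the origin $u_t$ is a smooth function of $z$, and
\[
h(z):=pu_t-\mathcal L=\tfrac12|z|^2+O(|z|^3).
\]
The equation \eqref{KG} is equivalent to
\begin{equation}\label{system}
\p_tz=\cJ\nabla h(z),\qquad q=\p_xu,\qquad
\cJ=\begin{pmatrix}0&0&1\\0&0&\p_x\\-1&\p_x&0\end{pmatrix},
\end{equation}
and the energy is locally conserved:
\begin{equation}\label{local:energy}
\p_th(z)=\p_x(h_ph_q).
\end{equation}
After multiplication by $\nabla^2h(z)$, \eqref{system} is a symmetric hyperbolic system. We use the classical local theory \cite{Kato75}: for $N\ge2$, small $H^N$ data give a unique solution which is continuous in $H^N$, depends continuously on the data, keeps any additional Sobolev regularity, and can be continued while its $H^N$ norm is small. It therefore suffices to prove a priori estimates for $H^\infty$ solutions. From now on we assume
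\begin{equation}\label{BA}
\sup_{0\le t\le T}\|z(t)\|_{H^N}\le C_*\ve,\qquad T\le\ve^{-M}.
\end{equation}

The constants are chosen in the order $M$, $\delta$, $N$, $C_*$, $\ve_0$, where $\delta=\delta(M)>0$ is small. Set
\begin{equation}\label{param}
L=\ve^{-\delta},\quad K=L^8,\quad \kappa=\ve^{1/2},\quad\tau=\ve^{M+3},\quad
J=\lceil(M+3)/\delta\rceil,\quad N_0=10J^2 .
\end{equation}
Thus $L^{-J}\le\tau$ and $T\tau\le\ve^3$. We write $X\ls Y$ or $X=O(Y)$ if $|X|\le CY$, where $C$ may depend on $G,M,\delta,N,C_*$ but not on $\ve$, $T$ or the data. We write
\[
X\la Y\quad\text{or}\quad X=O^*(Y)
\]
if $X\ls K^{C}Y$ with an exponent $C$ that \emph{depends only on $M$}. For example $\log(1/\ve)\la1$. Only finitely many such exponents occur, and we choose $\delta$ so small that all these powers of $K$ are at most $\ve^{-1/100}$.

The Fourier transform is unitary, $D=-i\p_x$, $\Lambda(\xi)=\w\xi$, $\Lambda=\Lambda(D)$ and $\w{f_1,f_2}=\int f_1\overline{f_2}dx$. A norm without subscript is the $L^2$ norm. Fix an even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Fix an even function $b$ with
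\begin{equation}\label{b}
b\approx\w x^{-4},\qquad|b'|\ls b,\qquad\int b\,dx=1,\qquad\supp\hat b\subset[-1,1].
\end{equation}
One obtains such a function by convolving $\w x^{-4}$ with the square of a real even band-limited Schwartz function. The low frequencies are measured by
\begin{equation}\label{a}
a(\xi)=\Big(\frac{\w\xi}{\w{\xi/L^4}}\Big)^{N+1/2},\qquad\|f\|_a=\|a(D)f\| .
\end{equation}
Note that $1\le a\le L^{4N+2}$, $|a'|+|a''|\ls a$ and $a(\xi+\zeta)\ls a(\xi)+a(\zeta)$. In particular the values of $a$ on an interval of bounded length are comparable.

\subsection{Partial balayage}

Fix a level $\lambda\in[\ve^{3/2},\ve]$. In this subsection $\mu\ge0$ is a function on $\R$ with $\int a^2\mu\ls\ve^2$. For $r\ge0$ put
\[
\cM\mu(\xi,r)=\sup_{R>r}\frac1R\int_{\xi-R}^{\xi+R}a^2\mu\,d\zeta .
\]
The function
\[
\Gamma(\xi)=\int_0^\xi(\xi-\zeta)\big(\lambda a^{-2}-\mu\big)(\zeta)\,d\zeta
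\]
is $C^1$, and it grows quadratically because $a$ is bounded. Let $\Gamma^c$ be its convex envelope and let $\Sigma=\{\Gamma=\Gamma^c\}$ be the \emph{contact set}. The components of $\R\setminus\Sigma$ are called \emph{gaps}. They are bounded intervals on which $\Gamma^c$ is affine. On $\Sigma$ the two functions have the same derivative. Hence for every gap $\mathcal O$,
\begin{equation}\label{gap}
\int_{\mathcal O}\mu=\lambda\int_{\mathcal O}a^{-2}.
\end{equation}

\begin{definition}
The \emph{balayage} of $\mu$ at level $\lambda$ is the function $\tilde\mu$ equal to $\mu$ on $\Sigma$ and to $\lambda a^{-2}$ on the gaps. For $\theta\in C^1(\R)$, $\pi_\mu\theta$ is the continuous function which equals $\theta$ on $\Sigma$ and is affine on each gap.
\end{definition}

By \eqref{gap}, the increment of $(\Gamma^c)'$ between two contact points is the integral of $\lambda a^{-2}-\tilde\mu$. Both $(\Gamma^c)''$ and this function vanish on the gaps. Therefore
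\begin{equation}\label{balayage}
(\Gamma^c)''=\lambda a^{-2}-\tilde\mu,\qquad0\le a^2\tilde\mu\le\lambda .
\end{equation}
The derivative $(\pi_\mu\theta)'$ is obtained by averaging $\theta'$ over each gap. Each average is a value of $\theta'$ in that gap. So for $\theta\in C_c^2$, $(\pi_\mu\theta)''$ is a measure supported in $\Sigma$, of total variation at most $\|\theta''\|_{L^1}$.

\begin{lemma}\label{lem:gaps}
\begin{description}
\item[(i)] Every gap satisfies $|\mathcal O|\ls\ve^{1/2}$ and $\int_{\mathcal O}a^2\mu\approx\int_{\mathcal O}a^2\tilde\mu=\lambda|\mathcal O|$.
\item[(ii)] If $\xi\in\Sigma$, then $\cM\mu(\xi,0)\ls\lambda$.
\item[(iii)] Suppose that one of $\cM\mu(\xi,r)$, $\cM\tilde\mu(\xi,r)$ is $O(\lambda/K)$, where $r>0$. Then the two are comparable, and for $R\ge r$ every gap meeting $[\xi-R,\xi+R]$ has length $O(R/K)$.
\end{description}
\end{lemma}

\begin{proof}
By \eqref{gap}, $\lambda\min\{1,|\mathcal O|\}\sup_{\mathcal O}a^{-2}\ls\ve^2\sup_{\mathcal O}a^{-2}$. So $|\mathcal O|\ls\ve^2/\lambda\le\ve^{1/2}$, and the rest of (i) follows from \eqref{gap}.

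If $\xi\in\Sigma$, then
\[
0\le\Gamma(\xi+2R)+\Gamma(\xi-2R)-2\Gamma(\xi)=\int(2R-|\zeta-\xi|)_+(\lambda a^{-2}-\mu)\,d\zeta .
\]
This gives $\int_{\xi-R}^{\xi+R}a^2\mu\ls\lambda R$ for $R\le1$. For $R\ge1$ the same bound follows from $\ve^2\le\lambda$. This proves (ii).

For a gap as in (iii), part (i) gives $\lambda|\mathcal O|\ls(\lambda/K)(R+|\mathcal O|)$, so $|\mathcal O|\ls R/K$. All such gaps lie in $[\xi-2R,\xi+2R]$. By (i), the integral of either of $a^2\mu$, $a^2\tilde\mu$ over $[\xi-R,\xi+R]$ is then bounded by a constant times the integral of the other over the doubled interval.
\end{proof}

\begin{lemma}\label{lem:derivative}
Let $t\mapsto\mu_t$ be Lipschitz and almost everywhere differentiable in $L^1$, and let $\theta\in C_c^2(\R)$. Then $t\mapsto\int\theta\tilde\mu_t$ is Lipschitz, and for almost every $t$,
\begin{equation}\label{derivative}
\frac d{dt}\int\theta\,\tilde\mu_t\,d\xi=\int(\pi_{\mu_t}\theta)\,\p_t\mu_t\,d\xi .
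\end{equation}
\end{lemma}

\begin{proof}
The gaps have length less than one. So $\Gamma_t^c(\xi)$ is the minimum of the values at $\xi$ of the chords of $\Gamma_t$ with endpoints $\xi_-\in[\xi-1,\xi]$ and $\xi_+\in[\xi,\xi+1]$. It is therefore Lipschitz in $t$, locally uniformly in $\xi$.

Fix $(t,\xi)$ such that $\mu_s$ and $\Gamma_s^c(\xi)$ are differentiable at $s=t$. Let $\xi_\pm$ be the endpoints of the gap of $\mu_t$ containing $\xi$, or $\xi_\pm=\xi$ if $\xi$ is a contact point. The chord of $\Gamma_s$ with these endpoints lies above $\Gamma_s^c(\xi)$ for all $s$, with equality at $s=t$. The derivatives at $s=t$ thus agree, that is, $\p_t\Gamma^c=\pi\p_t\Gamma$ with $\pi=\pi_{\mu_t}$. Averaging over the gaps is a symmetric operation, and $\p_t\Gamma''=-\p_t\mu$. Hence \eqref{balayage} gives, for almost every $t$,
\[
\frac d{dt}\int\theta\tilde\mu=-\int\theta''\,\pi\p_t\Gamma=\int\theta'\,(\pi\p_t\Gamma)'=\int(\pi\theta)'\,\p_t\Gamma'=\int(\pi\theta)\,\p_t\mu .\qedhere
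\]
\end{proof}

\section{Higher order energy estimate}

Let $V=(V_1,V_2)^T=\p_x^N(q,p)^T$. Let $\Pi_k$ denote both the function $1-\chi(\xi/(4^kL^4))$ and the corresponding Fourier multiplier. Note that $\Pi_{k-1}=1$ on $\supp\Pi_k$. The aim of this section is the following estimate.

\begin{proposition}\label{prop:high}
Assume \eqref{BA} and let $k_0=2M+8$. Then $\|\Pi_{k_0}V(t)\|\le\|V(0)\|+\ve$ on $[0,T]$.
\end{proposition}

\subsection{Good unknown}

We measure the local size of the solution by
\[
\bar h=h(z)*b\approx|z|^2*b,\qquad\gamma=L(\bar h+\tau^2)^{1/2}.
\]
Split $z$ into $\chi(D/L)z$ and the remainder. The Cauchy-Schwarz inequality for the first part and Sobolev embedding for the second give
\begin{equation}\label{gamma}
|\p_x^jz|\ls L^j\gamma\quad(0\le j\le N-1),\qquad\gamma\ls L\ve .
\end{equation}
Multiplication by $m\in W^{2,\infty}$ is bounded on $H^{-2}$. So $m(D)$ is bounded on $L^2(b(x-y)dx)$, uniformly in $y$. Since $\gamma^2$ is a superposition of such weights and a constant,
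\begin{equation}\label{weighted}
\|\gamma\,m(D)f\|\ls\|m\|_{W^{2,\infty}}\|\gamma f\| .
\end{equation}
Let $S^l$ be the class of functions with $|m^{(j)}(\xi)|\ls_j(L^4+|\xi|)^{l-j}$ for all $j$. Then $S^{l-1}\subset L^{-4}S^l$.

\begin{lemma}\label{lem:good}
Let $2\le k\le k_0$. There are functions $\cU_\pm$, real smooth functions $c_\pm=c_\pm(z)$ vanishing at $z=0$, and a real $\omega_1\in S^{-1}$, such that
\begin{equation}\label{good:eq}
\p_t\cU_\pm=\big(\pm\p_x\pm i\omega_1(D)+c_\pm\p_x+\tfrac12(\p_xc_\pm)\big)\cU_\pm+\cQ_\pm+O_{L^2}(\tau),
\end{equation}
where
\begin{equation}\label{good:Q}
\|\gamma^{-1}\cQ_\pm\|\ls L^3\|\gamma\Pi_{k-1}V\| .
\end{equation}
Moreover, for $j=0,1$,
\begin{equation}\label{good:close}
\big\|\gamma^j\big(\cU_\pm-\Pi_k(V_2\pm V_1)\big)\big\|\ls L^{-8}\|\gamma^j\Pi_kV\|+L^3\ve\|\gamma^j\Pi_{k-1}V\| .
\end{equation}
\end{lemma}

The proof is in Appendix B.

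\subsection{Energy estimate}

\begin{proof}[Proof of Proposition \ref{prop:high}]
Set
\[
w_+=1+\ve^{-1}\int_{-\infty}^x\bar h\,dy,\qquad w_-=1+\ve^{-1}\int_x^\infty\bar h\,dy .
\]
Then $1\le w_\pm\le1+O(\ve)$, and \eqref{local:energy} gives $(\p_t\mp\p_x)w_\pm=-\ve^{-1}(h\mp h_ph_q)*b$. Here
\[
h\mp h_ph_q=\tfrac12\big(u^2+(p\mp q)^2\big)+O(\ve|z|^2).
\]
Since $q=\p_x\chi(D/L)u+O_{L^\infty}(\tau)$, we have $q^2*b\ls L^2u^2*b+\tau^2$. It follows that for some $c>0$,
\begin{equation}\label{ghost}
(\p_t\mp\p_x)w_\pm\le-c\ve^{-1}L^{-4}\gamma^2+O(\tau).
\end{equation}

We differentiate $\int w_\pm|\cU_\pm|^2$ using \eqref{good:eq}, and drop the index $\pm$. The terms with $c_\pm$ contribute $-\int c_\pm w_x|\cU|^2=O(\|\gamma\cU\|^2)$. The kernel $\mathsf k$ of $\omega_1(D)$ satisfies $|y\mathsf k(y)|\ls L^{-4}\w{L^4y}^{-10}$, and
\[
|w(x)-w(y)|\ls\ve^{-1}|x-y|\w{x-y}^4\,\bar h(x)^{1/2}\bar h(y)^{1/2}.
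\]
By Schur's test, $|\w{[w,\omega_1(D)]\cU,\cU}|\ls\ve^{-1}L^{-10}\|\gamma\cU\|^2$. Both contributions are absorbed by \eqref{ghost}. The term $\cQ$ contributes $O(L^3\|\gamma\cU\|\|\gamma\Pi_{k-1}V\|)$. With $X_k=\int_0^T\|\gamma\Pi_kV\|^2dt$, we obtain
\begin{equation}\label{high1}
\|\cU_\pm(t)\|^2+\frac c2\ve^{-1}L^{-4}\int_0^t\|\gamma\cU_\pm\|^2ds\le\|\cU_\pm(0)\|^2+O(X_{k-1}+\ve^3).
\end{equation}
Together with \eqref{good:close} this gives
\[
X_k\ls\ve L^4(\ve^2+X_{k-1}),\qquad2\le k\le k_0 .
\]
Since $X_1\le\ve^{-M}$ and $\ve L^4\le\ve^{1/2}$, we get $X_{k_0-1}\ls L^4\ve^3$. Now add the two inequalities \eqref{high1} for $k=k_0$ and use \eqref{good:close} with $j=0$. The result is $\|\Pi_{k_0}V(t)\|^2\le\|V(0)\|^2+O(L^{-8}\ve^2)$.
\end{proof}

\section{Resonance analysis and flux estimate}

\subsection{Normal form}

Let $U=2^{-1/2}(\Lambda^{1/2}u+i\Lambda^{-1/2}p)$, so that $\|U\|_a\ls\ve$. The Hamiltonian vector field $X_P$ of a real functional $P$ is defined by
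\begin{equation}\label{XP}
2\Re\w{X_P(\psi),\varphi}=dP(\psi)[i\varphi].
\end{equation}
Then \eqref{system} reads $\p_tU=X_H(U)$, where $H=\int h(z)dx$. The quadratic part of $H$ is $H_2=\w{\Lambda U,U}$, and $X_{H_2}=-i\Lambda$.

For $\sigma\in\{\pm1\}^n$ and a symbol $m$ on $\R^n$, put
\[
\cT^\sigma_m(f_1,\dots,f_n)(x)=\int_{\R^n}e^{ix\,\sigma\cdot\xi}m(\xi)\prod_{j=1}^n\hat f_j^{\,\sigma_j}(\xi_j)\,d\xi,\qquad
\Phi_\sigma(\xi)=\sum_{j=1}^n\sigma_j\w{\xi_j},
\]
where $\hat f^{\,+}=\hat f$ and $\hat f^{\,-}=\overline{\hat f}$. Let $n_0=M+4$. A \emph{regular Hamiltonian} of degree $n\in[3,n_0]$ is a functional
\[
P(\psi)=\sum_\sigma\int\cT^\sigma_{P_\sigma}(\psi,\dots,\psi)\,dx
\]
whose symbols are smooth, supported in $[-2K,2K]^n$, and satisfy $P_{-\sigma}=\overline{P_\sigma}$ and $\|P_\sigma\|_{C^{3n_0}}\la1$. It depends only on the restrictions of the $P_\sigma$ to the hyperplanes $\sigma\cdot\xi=0$. We call it \emph{resonant} if $|\Phi_\sigma|\le2K^{-2}$ on $\supp P_\sigma$. Let $\cX$ be the space of $L^2$ functions with Fourier support in $[-2K,2K]$, with the norm $\|\cdot\|_a$.

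\begin{lemma}\label{lem:nf}
Assume \eqref{BA}. There are $\psi\in C^1([0,T],\cX)$ and a sum $Z$ of resonant regular Hamiltonians of degrees $4,\dots,n_0$ such that
\begin{equation}\label{nf}
\|\psi-U\|_a\la\ve^2,\qquad\p_t\psi=-i\Lambda\psi+X_Z(\psi)+f,\qquad\|f\|_a\ls\tau .
\end{equation}
\end{lemma}

\begin{proof}
Let $H_n$ be the part of $H$ of degree $n$, and put
\[
H^\flat(\cdot)=H_2(\cdot)+\sum_{n=3}^{n_0}H_n(\chi(D/K)\,\cdot),\qquad U^\flat=\mathbf 1_{[-2K,2K]}(D)U .
\]
Each term in the sum is regular. We claim that
\begin{equation}\label{trunc}
\|\p_tU^\flat-X_{H^\flat}(U^\flat)\|_a+\|U-U^\flat\|_a\ls K\ve^{n_0}+L^{4N+2}K^{1-N}\ls\tau .
\end{equation}
The field $X_H$ consists of multipliers of order $1/2$ applied to $\nabla h(z)$. The Taylor remainder of $\nabla h(z)$ is $O(\ve^{n_0})$ in $H^N$, which accounts for the first term. All other errors contain a factor $z$ at frequency $\gtrsim K$, so they are $O(K^{1-N})$ in $L^2$. Since $a\le L^{4N+2}$ and $K=L^8$, \eqref{trunc} follows.

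If $P$ is regular of degree $n$, then Young's inequality and $a(\xi+\zeta)\ls a(\xi)+a(\zeta)$ show that $X_P$ comes from a real $(n-1)$-linear map on $\cX$ of norm $O^*(1)$. The bracket $\{P,P'\}=dP[X_{P'}]$ of regular Hamiltonians of degrees $n,n'$ is regular of degree $n+n'-2$, as long as this is at most $n_0$. Indeed its symbols are sums of products of a symbol of $P$ and a symbol of $P'$, in which the contracted variable is replaced by a signed sum of the others. Also $\{H_2,P'\}$ has symbols $i\Phi_\sigma P'_\sigma$. So if $P$ is regular, then
\[
P'_\sigma=i\,\frac{1-\chi(K^2\Phi_\sigma)}{\Phi_\sigma}\,P_\sigma
\]
defines a regular $P'$ for which $P+\{H_2,P'\}$ is resonant.

For $n=3,\dots,n_0$ in turn, we take $P$ to be the part of degree $n$ of the current Hamiltonian and compose with the time one flow of $X_{P'}$. This makes the part of degree $n$ resonant and leaves the lower degrees unchanged. By the Lie series, the parts of degree at most $n_0$ remain regular. The composition $\Psi$ of these flows is symplectic. The maps $\Psi^{\pm1}$ are analytic on a ball of the complexification of $\cX$ whose radius has reciprocal $O^*(1)$, and they equal $\mathrm{Id}+O^*(\|\cdot\|_a^2)$ there. By Cauchy's estimates, on a smaller ball of the same kind,
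\[
X_{H^\flat\circ\Psi}(\psi)=-i\Lambda\psi+X_Z(\psi)+O^*(\|\psi\|_a^{n_0}),
\]
where $Z$ is a sum of resonant terms of degrees $3,\dots,n_0$.

Since $(\w\xi+\w\zeta)^2-\w{\xi+\zeta}^2\ge1$, we have $|\Phi_\sigma|\gtrsim K^{-1}$ when $n=3$, $\sigma\cdot\xi=0$ and $|\xi_j|\le2K$. So the cubic part of $Z$ vanishes. Then $\psi=\Psi^{-1}(U^\flat)$ satisfies \eqref{nf}, by \eqref{trunc}.
\end{proof}

The next lemma says that a resonant interaction either contains two disjoint pairs of distinct velocities, or takes place among nearby frequencies.

\begin{lemma}\label{lem:geom}
Let $4\le n\le n_0$, $0<d\le K^{-2}$ and $\xi\in[-3K,3K]^n$. Suppose that $|\sigma\cdot\xi|\le d$ and $|\Phi_\sigma(\xi)|\le3K^{-2}$. Then at least one of the following holds.
\begin{description}
\item[(a)] There are four distinct indices with $|\xi_{j_1}-\xi_{j_2}|\ge d$ and $|\xi_{j_3}-\xi_{j_4}|\ge d$.
\item[(b)] $\sum_j\sigma_j=0$ and $\max_{j,l}|\xi_j-\xi_l|\ls d$.
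\end{description}
\end{lemma}

\begin{proof}
Suppose that (a) fails. If some pair, say $\xi_1,\xi_2$, is at distance at least $d$, then $\xi_3,\dots,\xi_n$ are within $d$ of one another, and either $|\xi_1-\xi_3|<d$ or $|\xi_2-\xi_4|<d$. So in all cases we may relabel to get $|\xi_j-\xi_n|\le2d$ for $j\ge2$. Let $k=\sum_{j\ge2}\sigma_j$. Then
\[
\sigma_1\xi_1=-k\xi_n+O(d),\qquad\sigma_1\w{k\xi_n}+k\w{\xi_n}=O(K^{-2}).
\]
Since $\w{k\xi_n}^2-k^2\w{\xi_n}^2=1-k^2$, the second relation gives $1-k^2=O(K^{-1})$. So $k=\pm1$, and the same relation then forces $k=-\sigma_1$. The first relation becomes $\xi_1=\xi_n+O(d)$.
\end{proof}

\subsection{The bilinear norm}

From now on $\mu_t=|\hat\psi(t)|^2$, so $\int a^2\mu_t\ls\ve^2$. For an interval $I=[\xi_I-r,\xi_I+r]$, let $kI$ be its concentric dilate and put
\[
\chi_I(\xi)=\chi\Big(\frac{\xi-\xi_I}r\Big),\quad a_I=a(\xi_I),\quad\phi_I=a_I\chi_I(D)\psi,\quad\phi_I^*=\phi_{20I},\quad b_r(x)=\kappa r\,b(\kappa rx).
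\]
A \emph{window} is an interval of radius $r\le K^{-3}$. We may always assume $|\xi_I|\le3K$, since otherwise $\phi_I^*=0$.

\begin{definition}
A window $I$ is \emph{$\eta$-thin at time $t$} if $\cM\mu_t(\xi_I,r)\le\eta$. Two windows $I,I'$ are \emph{separated} if they have the same radius $r$ and $|\xi_I-\xi_{I'}|\ge1000r$. We set
\begin{equation}\label{Y}
Y(\eta)=\sup_{I,I',y}\int_{E_\eta(I,I')}\int_\R(|\phi_I|^2*b_r)(t,x+y)\,|\phi_{I'}(t,x)|^2\,dx\,dt .
\end{equation}
The supremum is over all separated pairs and all $y\in\R$, and $E_\eta(I,I')$ is the set of $t\in[0,T]$ at which both windows are $\eta$-thin.
\end{definition}

A pair of radius $r$ contributes $O(Tr)$ to \eqref{Y}. Thus $Y(\eta)\ls\ve^{-M}$, and pairs with $r\le\tau$ contribute $O(\ve^3)$.

We write $\cA(f_1,\dots,f_n)$ for an expression
\[
\int_{\R^n}\int_\R\prod_{j=1}^n|f_j(x+y_j)|\,dx\,d\nu(y),
\]
where $\nu$ is a probability measure. The measure may change from line to line and may depend on $\ve$ and on the windows. \emph{It never depends on $t$, on the $f_j$, or on the functions $g,w$ introduced below.} We abbreviate $\cA_I(F)=\cA(F,\phi_I^*,\phi_I^*)$.

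Since $\hat\phi_I$ is supported in $2I$, we have $|\phi_I|^2\ls|\phi_I|^2*(r\w{r\,\cdot}^{-4})\ls\kappa^{-1}|\phi_I|^2*b_r$ and $\|\phi_I\|_{L^\infty}\ls1$. Suppose that the windows $I_1,\dots,I_n$ contain two separated pairs with four distinct indices, and that all of them are $\eta$-thin for $t\in E$. The Cauchy-Schwarz inequality then gives
\begin{equation}\label{four}
\int_E\cA(\phi_{I_1},\dots,\phi_{I_n})\,dt\ls\kappa^{-1}Y(\eta).
\end{equation}

\subsection{Flux estimate}

Fix a window $I$ of radius $r\ge\tau$ and a level $\lambda\in[\ve^{3/2},\ve]$. A real Lipschitz function $g$ is \emph{adapted} to $I$ if $\supp g\subset7I$ and $g''$ is a measure of total variation $O(1/r)$. The kernel of $g(D)$ is then $O(r\w{rx}^{-2})$. We call $g$ \emph{admissible at time $t$} if in addition
\begin{equation}\label{admissible}
\cM\mu_t(\xi_0,0)\ls\lambda\qquad\text{for all }\xi_0\in\supp g''.
\end{equation}
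A real bounded function of $x$ is \emph{slow} if its Fourier support lies in $[-\kappa r,\kappa r]$. A \emph{weight} is a slow function with $1\le w\ls1$.

\begin{proposition}\label{prop:flux}
There is a function $\Theta_I(t)\ge0$ with
\begin{equation}\label{Theta}
\int_0^T\Theta_I\,dt\la\kappa^{-1}Y(K^6\lambda)+\ve^3
\end{equation}
such that for every $t$, every weight $w$, and every $g$ admissible at time $t$,
\begin{equation}\label{flux}
a_I^2\big|\Re\w{g(D)\big(w(X_Z(\psi)+f)\big),w\psi}\big|\la\Theta_I(t)+\lambda r\,\cA_I(w').
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi^*=\chi_{20I}(D)\psi$ and $\varphi=wg(D)(w\psi)=wg(D)(w\psi^*)$. The Fourier support of $\varphi$ lies in $8I$. The contribution of $f$ is $O(\tau)$. By \eqref{XP} it remains to estimate $a_I^2dZ(\psi)[i\varphi]$. We may assume $g\ne0$. Then \eqref{admissible} implies that $I$ is $O(\lambda)$-thin, and so
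\begin{equation}\label{Bernstein}
\|\psi^*\|_{L^\infty}^2\ls\lambda r^2 .
\end{equation}

\medskip
\noindent\textbf{Step 1. Decomposition of the frequency space.}
Let $R\in[\tau,20K]$ be dyadic and let $\rho=K^{-5}R$. An \emph{$R$-cube} is a product $Q=I_1\times\dots\times I_n$ of windows of radius $\rho$ with centres in $\rho\Z$. Let $(\zeta_Q)$ be a smooth partition of unity at scale $\rho$, with $\supp\zeta_Q\subset Q$. We call $Q$ \emph{transversal} if its centre satisfies (a) of Lemma \ref{lem:geom} with $d=K\rho$. For such a cube put
\[
\Theta_Q(t)=\cA(\phi_{3I_1},\dots,\phi_{3I_n})
\]
if all the $3I_j$ are $K^6\lambda$-thin at time $t$, and $\Theta_Q(t)=0$ otherwise. The measure in $\cA$ is the one produced by the kernel bounds below. Define
\[
\Theta_I=\tau+\sum_{n=4}^{n_0}\sum_R\min\{1,R/r\}\sum_Q\Theta_Q .
\]
The last sum is over the transversal $R$-cubes within distance $O(R)$ of the segment $\{(\xi_0,\dots,\xi_0):\xi_0\in7I\}$. There are $O^*(\max\{1,r/R\})$ such cubes and $O^*(1)$ values of $R$. So \eqref{Theta} follows from \eqref{four}.

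For $\xi_0\in\R$ we use the dyadic cutoffs
\[
\Delta_R^{\xi_0}(\xi)=\prod_j\chi\Big(\frac{\xi_j-\xi_0}R\Big)-\prod_j\chi\Big(\frac{2(\xi_j-\xi_0)}R\Big).
\]
On the support of $\Delta_R^{\xi_0}$ we have $R/2\le\max_j|\xi_j-\xi_0|\le2R$, and this support meets $O^*(1)$ $R$-cubes. If $\cM\mu_t(\xi_0,R)\ls\lambda$, then the tripled sides of these cubes are $O(K^5\lambda)$-thin, and hence $K^6\lambda$-thin.

\medskip
\noindent\textbf{Step 2. Interactions with a distant frequency.}
Up to the order of the variables, $dZ(\psi)[i\varphi]-dZ(\psi^*)[i\varphi]$ is a finite sum of terms $\pm i\int\cT_m^\sigma(\varphi,\psi,\dots,\psi)dx$, where
\[
m=Z_\sigma(\xi)\chi_{8I}(\xi_1)\Big(1-\prod_{j\ge2}\chi_{20I}(\xi_j)\Big).
\]
Decompose $m$ into the pieces $m\Delta_R^{\xi_I}\zeta_Q$, with $r\le R\le20K$. On the support of a piece, $|\xi_1-\xi_I|\le16r$ and $\max_j|\xi_j-\xi_I|\ge\max\{20r,R/2\}$. Hence $\max_j|\xi_j-\xi_1|\gtrsim R$ there. A piece contributes only if its support meets the hyperplane $\sigma\cdot\xi=0$. In that case Lemma \ref{lem:geom} applies to the centre of $Q$ with $d=K\rho=K^{-4}R$. Alternative (b) is impossible, so $Q$ is transversal.

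Since $\kappa r\ll\rho$, the function $\chi_{I_1}(D)\varphi$ is unchanged if $\psi$ is replaced by $\chi_{3I_1}(D)\psi$ in the definition of $\varphi$. It is therefore bounded pointwise by a constant times a fixed average of translates of $|\chi_{3I_1}(D)\psi|$. The relation $\sigma\cdot\xi=0$ gives $a_I\approx a_{I_1}\ls\prod_{j\ge2}a_{I_j}$. By Lemma \ref{lem:kernel}, the piece multiplied by $a_I^2$ contributes $O^*(\Theta_Q(t))$. The sum of all pieces is $O^*(\Theta_I(t))$.

\medskip
\noindent\textbf{Step 3. Two commutators.}
It remains to treat $a_I^2dZ(\psi^*)[i\varphi]$. Write $\varphi=w^2g(D)\psi^*+w[g(D),w]\psi^*$. We have
\[
|[g(D),w]\psi^*(x)|\ls\int r\w{ry}^{-2}|w(x-y)-w(x)|\,|\psi^*(x-y)|\,dy .
\]
For $|y|\le\tau^{-2}$ we use $|w(x-y)-w(x)|\le|y|\int_0^1|w'(x-sy)|ds$. Also
\[
\int_{|y|\le\tau^{-2}}r\w{ry}^{-2}|y|\,dy\la r^{-1},\qquad\int_{|y|>\tau^{-2}}r\w{ry}^{-2}dy\ls\tau .
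\]
Every term of $Z$ has degree at least four, so we can apply \eqref{Bernstein} to two factors. By Lemma \ref{lem:kernel}, the commutator contributes $O^*(\lambda r\cA_I(w')+\tau)$.

Let $Z_\sigma^j$ be obtained from $Z_\sigma$ by replacing $\xi_j$ with $\xi_j-\sigma_j(\sigma\cdot\xi)$. This symbol agrees with $Z_\sigma$ on the hyperplane and is independent of $\xi_j$. Hence
\[
dZ(\psi^*)[iw^2g(D)\psi^*]=i\sum_{n,\sigma}\sum_{j=1}^n\int w^2\,\cT^\sigma_{\sigma_jg(\xi_j)Z_\sigma^j}(\psi^*,\dots,\psi^*)\,dx .
\]
The difference $Z_\sigma^j-Z_\sigma$ is $\sigma\cdot\xi$ times a smooth symbol whose derivatives of order at most $2n$ are $O^*(1)$. By \eqref{kernel2} and \eqref{Bernstein}, replacing $Z_\sigma^j$ with $Z_\sigma$ costs $O^*(\lambda r^2\cA_I(w'))$ after multiplication by $a_I^2$. We are left with the symbols $Z_\sigma\sum_j\sigma_jg(\xi_j)$.

\medskip
\noindent\textbf{Step 4. The flux through one frequency.}
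We have $g(\xi)=\frac12\int|\xi-\xi_0|\,g''(d\xi_0)$, and $g''$ has total variation $O(1/r)$. So it suffices to prove, uniformly for $\xi_0\in\supp g''$, that
\begin{equation}\label{flux:point}
a_I^2\Big|\int w^2\cT_m^\sigma(\psi^*,\dots,\psi^*)dx\Big|\la r\Theta_I(t)+\lambda r^2\cA_I(w'),\qquad
m=Z_\sigma\sum_j\sigma_j|\xi_j-\xi_0| .
\end{equation}
Let $R_0\in[\tau,2\tau)$ be dyadic. On $(40I)^n$, split $m$ into $m\prod_j\chi((\xi_j-\xi_0)/R_0)$ and the $O^*(1)$ nonzero pieces $m\Delta_R^{\xi_0}\zeta_Q$ with $R_0<R\le100r$.

The first symbol has size $O^*(\tau)$. Its inputs can be localized to intervals of length $O(\tau)$, after which they are $O(\tau^{1/2})$ in $L^\infty$. By Lemma \ref{lem:kernel} it contributes $O^*(\tau^2)$, and $\tau^2\le r\Theta_I$. Each of the other pieces satisfies the hypothesis of Lemma \ref{lem:kernel} with $B\la R$. Let $\xi_Q$ be the centre of its cube.

\smallskip
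\noindent\emph{Case 1: $Q$ is transversal.} By \eqref{admissible}, the $3I_j$ are $K^6\lambda$-thin. The piece contributes $O^*(R\Theta_Q(t))$, which is $O^*(r\Theta_I(t))$.

\smallskip
\noindent\emph{Case 2: $|\sigma\cdot\xi_Q|\ge K\rho$.} Then $|\sigma\cdot\xi|\ge\rho$ on $Q$. So the piece is $\sigma\cdot\xi$ times a symbol with $B\la R/\rho\la1$. By \eqref{kernel2} and \eqref{Bernstein}, it contributes $O^*(\lambda r^2\cA_I(w'))$.

\smallskip
\noindent\emph{Case 3: neither holds.} Then $\xi_Q$ satisfies (b) of Lemma \ref{lem:geom} with $d=K^{-4}R$. Since $\max_j|\xi_j-\xi_0|\gtrsim R$ on $Q$, all the $\xi_j-\xi_0$ have the same sign there. As $\sum_j\sigma_j=0$, we get
\[
\sum_j\sigma_j|\xi_j-\xi_0|=\pm\,\sigma\cdot\xi\qquad\text{on }Q .
\]
The piece is therefore estimated as in Case 2.

\smallskip
The measures in Lemma \ref{lem:kernel} depend only on the size of the cube and not on $\xi_0$. This proves \eqref{flux:point}.
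\end{proof}

For a weight $w$, an adapted $g$ and a slow $F$, define
\[
\cB_I^w(g,F)=2a_I^2\Re\w{g(D)(F\psi),w\psi}.
\]

\begin{lemma}\label{lem:linear}
\begin{description}
\item[(i)] $|\cB_I^w(g,F)|\ls\cA_I(F)$.
\item[(ii)] Let $F=F_0*b_r$, where $F_0$ is a nonnegative bounded function or a Dirac mass. If $g\ge c\chi_I^2$ with $0\le c\le1$, then
\[
\cB_I^w(g,F)\ge c\int F|\phi_I|^2dx-O^*(\kappa\cA_I(F)).
\]
\item[(iii)] $2a_I^2\Re\w{g(D)(-iw\Lambda\psi),w\psi}=\cB_I^w(g\Lambda',w')+O(\kappa r\cA_I(w'))$.
\end{description}
\end{lemma}

The proof is in Appendix A. Now let the weight $w$ be Lipschitz in $t$, uniformly in $x$. Since $\lambda\le\kappa$, part (iii) and Proposition \ref{prop:flux} give the following identity for almost every $t$ and every $g$ admissible at that time:
\begin{equation}\label{transport}
a_I^2\int g\,\p_t\big(|\hat\psi|^2+|\widehat{w\psi}|^2\big)d\xi=\cB_I^w(g,\p_tw)+\cB_I^w(g\Lambda',w')+O^*\big(\kappa r\cA_I(w')+\Theta_I\big).
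\end{equation}
In particular, for $w=1$,
\begin{equation}\label{transport0}
a_I^2\Big|\int g\,\p_t\mu_t\,d\xi\Big|\la\Theta_I(t).
\end{equation}

\section{Lower order energy estimate and proofs of the theorems}

\subsection{Bilinear estimate}

\begin{proposition}\label{prop:bilinear}
Assume \eqref{BA}. For $\ve^{3/2}\le\eta\le\ve^{5/4}$,
\begin{equation}\label{recursion}
Y(\eta)\la\eta^2+\kappa\,Y(K^7\eta).
\end{equation}
Consequently $Y(K^6\ve^{3/2})\la\ve^3$.
\end{proposition}

\begin{proof}
To deduce the last assertion, put $\eta_k=K^{6+7k}\ve^{3/2}$ for $0\le k\le3M+9$. By \eqref{recursion} and the choice of $\delta$, $Y(\eta_k)\le O^*(\ve^3)+\ve^{1/3}Y(\eta_{k+1})$ for $k<3M+9$. Now iterate and use $Y\ls\ve^{-M}$ at the last step.

To prove \eqref{recursion}, fix $y_0\in\R$ and separated windows $I,I'$ of radius $r$. We may assume $r\ge\tau$. Since $b_r$ is even, exchanging $I$ and $I'$ in \eqref{Y} only changes the sign of the translation. So we may also assume $d:=\xi_I-\xi_{I'}>0$. All balayages in this proof are at the level $\lambda=K\eta$. Write $\bar Y=Y(K^7\eta)$ and $\bar\Theta=\kappa^{-1}\bar Y+\ve^3$.

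\medskip
\noindent\textbf{Step 1. A cutoff in time.}
Let $\mathcal I$ consist of the intervals $2^kI$ and $2^kI'$, $k\ge0$, of radius at most $K^{-3}$. Put
\[
\beta_0(t)=\max_{I_0\in\mathcal I}\frac{a_{I_0}^2}{|I_0|}\int\chi_{I_0}\tilde\mu_t\,d\xi .
\]
Radii $R\ge K^{-3}/2$ contribute $O(K^3\ve^2)\le\eta$ to $\cM\tilde\mu_t$. So Lemma \ref{lem:gaps}(iii) gives a constant $C_0$ with two properties. First, $\beta_0\le C_0\eta$ on $E_\eta(I,I')$. Second, both $I$ and $I'$ are $O(\eta)$-thin on
\[
E:=\{t\in[0,T]:\beta_0(t)\le2C_0\eta\}.
\]
Let $\beta=\chi(\beta_0/(C_0\eta))$. This function is Lipschitz, equals $1$ on $E_\eta(I,I')$, and vanishes outside $E$. For $t\in E$ and $I_0\in\mathcal I$, Lemma \ref{lem:gaps}(ii) and (iii) show that $\pi_{\mu_t}\chi_{I_0}$ is admissible for $I_0$. By \eqref{derivative}, \eqref{transport0} and \eqref{Theta},
\begin{equation}\label{beta}
\int_0^T|\beta'|\,dt\la\frac{\bar\Theta}{\eta r}.
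\end{equation}

\medskip
\noindent\textbf{Step 2. Localized masses.}
For a weight $w$ put
\[
\mu^w=|\hat\psi|^2+|\widehat{w\psi}|^2,\qquad\cF_I[w]=a_I^2\int\chi_{3I}\,\widetilde{\mu^w}\,d\xi,
\]
and define $\cF_{I'}[w]$ in the same way. Multiplication by $w$ is bounded on $L^2$ and moves frequencies by at most $\kappa r$. Cutting the frequency line into intervals of length $r$, we get $\int a^2\mu^w\ls\ve^2$ and $\cM\mu^w(\xi,r)\ls\cM\mu(\xi,r)$. By \eqref{balayage}, at all times
\begin{equation}\label{Fbound}
0\le\cF_I[w],\ \cF_{I'}[w]\ls\lambda r .
\end{equation}

Let $t\in E$ and $g=\pi_{\mu^w}\chi_{3I}$. The gaps of $\mu^w$ that meet $6I$ have length $O(r/K)$. So $g$ is adapted to $I$, $g\ge0$, and $g=1$ on $2I$. In particular $g\ge\chi_I^2$. Since $\mu\le\mu^w$, Lemma \ref{lem:gaps}(ii) shows that $g$ is admissible. By Lemma \ref{lem:derivative}, for almost every $t\in E$ the derivative of $\cF_I[w]$ is the right side of \eqref{transport}. The same holds for $I'$.

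Let $v=\Lambda'((\xi_I+\xi_{I'})/2)$. Since $\Lambda''(\xi)=\w\xi^{-3}$ and $d\ge1000r$,
\begin{equation}\label{speeds}
0\le\Lambda'-v\le d\quad\text{on }7I,\qquad K^{-3}d\ls v-\Lambda'\le d\quad\text{on }7I' .
\end{equation}
For either window, $d^{-1}(\Lambda'-v)g$ is adapted whenever $g$ is.

\medskip
\noindent\textbf{Step 3. The mass of the faster wave to the left of a point.}
Put
\[
w_y(x)=1+\int_{-\infty}^{y-x}b_r(s)\,ds,\qquad\sm(t,y)=\cF_I[w_y](t).
\]
By Lemma \ref{lem:derivative}, $\sm$ is Lipschitz in $(t,y)$. Let $F=b_r(y-\cdot)=\p_yw_y=-w_y'$. For almost every $(t,y)\in E\times\R$,
\begin{align*}
\p_y\sm&=\cB_I^{w_y}(g,F),\\
-(\p_t+v\p_y)\sm&=\cB_I^{w_y}\big((\Lambda'-v)g,F\big)+O^*\big(\kappa r\cA_I(F)+\Theta_I\big).
\end{align*}
Here $g$ depends on $(t,y)$, but the measures in $\cA_I$ do not. Thus all the expressions $\cA_I(F)$ that occur are $O(\sn^*(t,y))$, where
\[
\sn=|\phi_I|^2*b_r,\qquad\sn^*=|\phi_I^*|^2*b_r*\nu
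\]
for a fixed probability measure $\nu$ on $\R$. By Lemma \ref{lem:linear}(i), (ii) and \eqref{speeds}, we can write
\begin{equation}\label{m}
\begin{aligned}
\p_y\sm&=F_1+O^*(\kappa\sn^*),&\qquad&\sn\le F_1\ls\sn^*,\\
-(\p_t+v\p_y)\sm&=F_2+O^*(\kappa d\,\sn^*+\Theta_I),&&0\le F_2\ls d\,\sn^* .
\end{aligned}
\end{equation}

\medskip
\noindent\textbf{Step 4. The interaction functional.}
Write $F^\sharp(x)=(F*b_r)(x+y_0)$. By \eqref{Fbound},
\[
w(t,x)=1+(\lambda r)^{-1}\sm^\sharp(t,x)
\]
is a weight. We differentiate $\cF_{I'}[w]$, with $g=\pi_{\mu^w}\chi_{3I'}$. By bilinearity,
\[
\cB_{I'}^w(g,\p_tw)+\cB_{I'}^w(g\Lambda',w')=\cB_{I'}^w(g,\p_tw+vw')-\cB_{I'}^w\big((v-\Lambda')g,w'\big).
\]
Insert \eqref{m}. We estimate its error terms by Lemma \ref{lem:linear}(i), noting that $\cA_{I'}(1)\le\|\phi_{I'}^*\|^2\ls\lambda r$ on $E$. For almost every $t\in E$ we obtain
\[
\lambda r\frac d{dt}\cF_{I'}[w]=-\cB_{I'}^w(g,F_2^\sharp)-\cB_{I'}^w\big((v-\Lambda')g,F_1^\sharp\big)
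+O^*\big(\kappa d\,\cA_{I'}(\sn^{*\sharp})+\lambda r(\Theta_I+\Theta_{I'})\big).
\]
Apply Lemma \ref{lem:linear}(ii) to the first term with $c=0$, and to $d^{-1}$ times the second with $c\approx K^{-3}$. Since $b_r*b_r\gtrsim b_r$, there is $c_1>0$ such that
\begin{equation}\label{Morawetz}
\begin{split}
&\lambda r\frac d{dt}\cF_{I'}[w]+c_1K^{-3}d\int\sn(x+y_0)|\phi_{I'}(x)|^2dx\\
&\qquad\le O^*\big(\kappa d\,\cA_{I'}(\sn^{*\sharp})+\lambda r(\Theta_I+\Theta_{I'})\big).
\end{split}
\end{equation}

By a partition of unity on $40I$, $|\phi_I^*|$ is bounded by a constant times a sum of averages of translates of $O(1)$ functions $|\phi_{I_0}|$, where $I_0$ has radius $r/2$ and centre in $41I$. The same holds for $I'$. A window of the first family and a window of the second are separated, and both are $O(\eta)$-thin on $E$. Since $b_r\ls b_{r/2}$, it follows that
\[
\int_E\cA_{I'}(\sn^{*\sharp})\,dt\ls\bar Y .
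\]
Multiply \eqref{Morawetz} by $\beta$ and integrate by parts in time. Using \eqref{Fbound}, \eqref{beta} and \eqref{Theta}, we get
\[
d\int_0^T\beta\int\sn(x+y_0)|\phi_{I'}(x)|^2dx\,dt\la\lambda^2r^2+\lambda r\bar\Theta+\kappa d\,\bar Y .
\]
Divide by $d\ge r$. Since $\lambda\la\eta$, $\lambda\kappa^{-1}\le\kappa$ and $\ve^3\le\eta^2$, the right side becomes $O^*(\eta^2+\kappa\bar Y)$. This proves \eqref{recursion}.
\end{proof}

\subsection{Lower order energy estimate}

\begin{proposition}\label{prop:low}
Assume \eqref{BA}. If $\|\vartheta\|_{C^2(\R)}\ls1$, then for $t\in[0,T]$,
\[
\Big|\int\vartheta a^2\big(|\hat U(t)|^2-|\hat U(0)|^2\big)d\xi\Big|\la\ve^{5/2}.
\]
\end{proposition}

\begin{proof}
We may assume that $\vartheta$ is real. By \eqref{nf}, replacing $U$ with $\psi$ costs $O^*(\ve^3)$. On $[-2K,2K]$ write $\vartheta a^2=\sum_Ia_I^2\theta_I$. Here $I$ runs over $O^*(1)$ windows of radius $r=K^{-3}$, $\supp\theta_I\subset I$, and $|\theta_I^{(j)}|\ls r^{-j}$ for $j\le2$.

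Take the balayage at the level $\lambda=\ve^{3/2}$. All gaps have length $O(\ve^{1/2})\ll r$, so $\pi_{\mu_t}\theta_I$ is admissible at every time. By \eqref{derivative}, \eqref{transport0}, \eqref{Theta} and Proposition \ref{prop:bilinear},
\[
a_I^2\Big|\int\theta_I(\tilde\mu_t-\tilde\mu_0)\,d\xi\Big|\la\kappa^{-1}\ve^3=\ve^{5/2}.
\]
On each gap, $\mu_t$ and $\tilde\mu_t$ have the same integral and $\theta_I$ has oscillation $O^*(\ve^{1/2})$. Hence at every time,
\[
a_I^2\Big|\int\theta_I(\mu_t-\tilde\mu_t)\,d\xi\Big|\la\ve^{1/2}\int a^2\mu_t\,d\xi\ls\ve^{5/2}.
\]
Summing over $I$ completes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
On the support of $1-\Pi_{k_0}$ we have $a\approx\w\xi^{N+1/2}$. Outside it, $|\hat u|\le|\hat q|$. So there is $C_1\ge1$, independent of $C_*$ and $\ve$, such that
\[
\|z\|_{H^N}\le C_1\big(\|U\|_a+\|\Pi_{k_0}V\|\big),\qquad\|z(0)\|_{H^N}+\|U(0)\|_a\le C_1\ve .
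\]
Choose $C_*=4C_1(C_1+1)$ and assume \eqref{BA}. For small $\ve$, Proposition \ref{prop:high} and Proposition \ref{prop:low} with $\vartheta=1$ show that both $\|\Pi_{k_0}V(t)\|$ and $\|U(t)\|_a$ are at most $(C_1+1)\ve$. Thus $\|z(t)\|_{H^N}\le C_*\ve/2$ on $[0,T]$.

By continuity and the local theory, an $H^\infty$ solution extends to $[0,\ve^{-M}]$ and satisfies \eqref{BA} there. Approximation of the data gives the same conclusion under \eqref{data}. Finally $\p_tu=h_p(z)$, which gives \eqref{bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We have $\sqrt2\Lambda^{1/2}U=\Lambda u+ip$ and $\|p-\p_tu\|_{H^N}\ls\ve^2$. So replacing $\cE$ with $2\w\xi|\hat U|^2$ in \eqref{frozen} costs $O(\ve^3)$. By \eqref{bound}, the frequencies $|\xi|\ge L^4$ contribute $O(L^{-4N})=O(\ve^3)$. The function $2\w\xi\vartheta(\xi)a(\xi)^{-2}\chi(\xi/L^4)$ is $O(1)$ in $C^2$. Proposition \ref{prop:low} therefore bounds the remaining part by $O^*(\ve^{5/2})$, which is $O(\ve^{12/5})$.
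\end{proof}

\appendix

\section{Estimates of Fourier multipliers}

\begin{lemma}\label{lem:kernel}
Let $m$ be continuous and supported in a cube $I_1\times\dots\times I_n$ of radius $\rho$. Suppose that for all $\alpha\in\{0,1,2\}^n$, $\p^\alpha m$ is a measure of total variation at most $B\rho^{n-|\alpha|}$. Then, for bounded $F$ and any weight $w$,
\begin{align}
\int|F\,\cT_m^\sigma(f_1,\dots,f_n)|\,dx&\ls B\,\cA(F,f_1,\dots,f_n),\label{kernel1}\\
\Big|\int w^2\,\cT^\sigma_{(\sigma\cdot\xi)m}(f_1,\dots,f_n)\,dx\Big|&\ls B\,\cA(w',f_1,\dots,f_n).\label{kernel2}
\end{align}
The measure in $\cA$ depends only on $n$ and $\rho$. On the right sides one may apply to $f_j$ any Fourier multiplier equal to $1$ on $I_j$.
\end{lemma}

\begin{proof}
With $f^+=f$ and $f^-=\bar f$, we have
\[
\cT_m^\sigma(f_1,\dots,f_n)(x)=\int\hat m(\sigma_1y_1,\dots,\sigma_ny_n)\prod_jf_j^{\sigma_j}(x+y_j)\,dy .
\]
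The hypothesis gives $|\hat m(y)|\ls B\prod_j\rho\w{\rho y_j}^{-2}$, and \eqref{kernel1} follows. Since $\p_x\cT_m^\sigma=i\cT^\sigma_{(\sigma\cdot\xi)m}$, an integration by parts gives \eqref{kernel2}. The last assertion holds because $\cT_m^\sigma$ depends only on the restrictions of the $\hat f_j$ to the $I_j$.
\end{proof}

The hypothesis holds, up to a constant, if $m$ is smooth and $|\p^\alpha m|\le B\rho^{-|\alpha|}$. If such a symbol is multiplied by $|\xi_j-\xi_0|$, then the hypothesis holds with $B(\rho+\operatorname{dist}(\xi_0,I_j))$ in place of $B$, because the second derivative of this factor is $2\delta_{\xi_0}$. These are the cases used in Section 4.

\begin{proof}[Proof of Lemma \ref{lem:linear}]
Since $F$ and $w$ are slow, we may replace $a_I\psi$ with $\phi=\phi_I^*$ throughout. If $\mathsf k$ is the kernel of $g(D)$, then
\[
\cB_I^w(g,F)=2\Re\iint\mathsf k(x-y)\,w(x)F(y)\,\phi(y)\overline{\phi(x)}\,dx\,dy,\qquad|\mathsf k(y)|\ls r\w{ry}^{-2}.
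\]
This gives (i).

For (ii), put $\zeta=(wF)^{1/2}$. By Bernstein's inequality and \eqref{b}, $|w'|\ls\kappa rw$ and $|F'|\ls\kappa rF$. With $s=\min\{1,\kappa r|x-y|\}$, it follows that
\[
|w(x)F(y)-\zeta(x)\zeta(y)|\ls s\,(F(x)+F(y)),\qquad|\zeta(x)-\zeta(y)|^2\ls s^2(F(x)+F(y)).
\]
Since $\int r\w{ry}^{-2}\min\{1,\kappa r|y|\}dy\la\kappa$, we obtain
\[
\cB_I^w(g,F)=2\w{g(D)(\zeta\phi),\zeta\phi}+O^*(\kappa\cA_I(F)),\qquad\|[\chi_I(D),\zeta]\phi\|^2\la\kappa\cA_I(F).
\]
Now (ii) follows from $\zeta^2\ge F$ and
\[
2\w{g(D)(\zeta\phi),\zeta\phi}\ge2c\|\chi_I(D)(\zeta\phi)\|^2\ge c\|\zeta\phi_I\|^2-2\|[\chi_I(D),\zeta]\phi\|^2 .
\]

For (iii), note that $g(D)\Lambda$ is self-adjoint. So the left side of (iii) equals $2\Re\w{g(D)\,i[\Lambda,w]\phi,w\phi}$. Let $\mathsf k_1$ be the kernel of the multiplier
\[
\big(\Lambda(\xi)-\Lambda(\xi_I)-\Lambda'(\xi_I)(\xi-\xi_I)\big)\chi_{50I}(\xi).
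\]
Then $\int y^2|\mathsf k_1(y)|dy\ls1$. The affine part of $\Lambda$ cancels in the following difference, so
\[
i[\Lambda,w]\phi-\Lambda'(D)(w'\phi)=i\int\mathsf k_1(y)\big(w(x-y)-w(x)+yw'(x-y)\big)\phi(x-y)\,dy .
\]
By Taylor's formula, the error in (iii) is $O(\cA_I(w''))$. Since $w'$ is slow, $w''$ is its convolution with a fixed kernel of $L^1$ norm $O(\kappa r)$. This proves (iii).
\end{proof}

\section{Construction of the good unknown}

\begin{proof}[Proof of Lemma \ref{lem:good}]
\textbf{Step 1. Symbols.}
For $n=0,1,2$, let $\cC_n$ consist of the finite linear combinations, with $O(1)$ coefficients, of products
\[
F(z)\prod_{i=1}^{n'}(L^{-1}\p_x)^{j_i}z_{l_i},\qquad n'\ge n,\quad j_i\ge0,
\]
where $F$ is smooth. Let $\cC_{\rm lin}$ consist of those with $n'=1$ and $F$ constant. All the orders $j_i$ that occur below are at most $3J^2$. We have $\cC_1=\cC_{\rm lin}+\cC_2$. By \eqref{system}, both $L^{-1}\p_x$ and $L^{-1}\p_t$ map $\cC_n$ to $\cC_{\max\{n,1\}}$. By \eqref{gamma}, $|c|\ls\gamma^n$ for $c\in\cC_n$.

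Let $\cC_nS^l$ consist of the finite sums of symbols $c(t,x)m(\xi)$ with $c\in\cC_n$ and $m\in S^l$, and define $\cC_{\rm lin}S^l$ likewise. Put $\Op(cm)=c\,m(D)$ and
\[
s_1\#s_2=\sum_{j<J}\frac1{j!}\p_\xi^js_1\,D^js_2 .
\]
For $s_1,s_2\in\cC_0S^1$ we have
\begin{equation}\label{composition}
\|\Op(s_1)\Op(s_2)-\Op(s_1\#s_2)\|_{L^2\to L^2}\ls L^{8-4J}.
\end{equation}
Indeed, for $m_1,m_2\in S^1$, Taylor's formula gives
\[
\Big|m_1(\xi+\zeta)-\sum_{j<J}\frac{\zeta^j}{j!}m_1^{(j)}(\xi)\Big||m_2(\xi)|\ls L^{8-4J}|\zeta|^J\w\zeta .
\]
Also $\|\p_x^Jc\|_{H^2}\ls1$ for $c\in\cC_0$, because $N\ge10J^2$. Young's inequality now gives \eqref{composition}.

\medskip
\noindent\textbf{Step 2. The equation for $V$.}
By Fa\`a di Bruno's formula,
\[
\p_x^N\nabla h(z)=\sum_{j=0}^J\binom Nj\p_x^j\big(\nabla^2h(z)\big)\,\p_x^{N-j}z+R_J ,
\]
where no factor in $R_J$ carries more than $N-J-1$ derivatives. After $J+1$ further differentiations, each factor has order at most $N$ and at most one has order $N$. Thus $\|R_J\|_{H^{J+1}}\ls1$ and $\|\Pi_1R_J\|_{H^1}\ls L^{-4J}$.

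In the sum we keep $\p_x^N(q,p)^T=V$. We replace $\p_x^{N-j}(q,p)^T$ with $\Pi_0(iD)^{-j}V$ for $j\ge1$, and $\p_x^{N-j}u$ with $\Pi_0(iD)^{-j-1}V_1$ for $j\ge0$. The omitted factors have frequency at most $2L^4$. After applying $\Pi_1$, the omitted terms therefore involve only frequencies at least $2L^4$ of the coefficients, and they are $O(L^{-4J})$ in $H^1$. Hence \eqref{system} gives
\begin{equation}\label{Veq}
\p_tV=\Op(\bA)V+f_1,\qquad\|\Pi_1f_1\|\ls L^{-4J},
\end{equation}
where $\bA=\bA_0(\xi)+i\xi(\bB(z)-\bB(0))+\bA_1$, with $\bA_1\in L\cC_1S^0$ and
\[
\bA_0=i\begin{pmatrix}0&\xi\\\xi+\Pi_0/\xi&0\end{pmatrix},\qquad
\bB=\begin{pmatrix}h_{pq}&h_{pp}\\h_{qq}&h_{pq}\end{pmatrix}.
\]

Let $\omega=\xi(1+\Pi_0\xi^{-2})^{1/2}$ and $\omega_1=\omega-\xi\in S^{-1}$. The rows
\[
\be_\pm(\xi)=(\pm\omega/\xi,\,1),\qquad\bl_\pm(z)=\big(\pm(h_{qq}/h_{pp})^{1/2},\,1\big)
\]
satisfy $\be_\pm\bA_0=\pm i\omega\be_\pm$ and $\bl_\pm\bB=(\pm1+c_\pm)\bl_\pm$, where
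\[
c_\pm=h_{pq}\pm\big((h_{pp}h_{qq})^{1/2}-1\big)\in\cC_1 .
\]
Note that $\be_\pm-\bl_\pm(0)\in S^{-2}$. Fix a sign and put
\[
\Omega=\pm i\omega+i\xi c_\pm+\tfrac12\p_xc_\pm,\qquad\tilde\be=\be_\pm+\bl_\pm(z)-\bl_\pm(0),\qquad
\cR(\bs)=\p_t\bs+\bs\#\bA-\Omega\#\bs .
\]
The operator in \eqref{good:eq} is $\Op(\Omega)$. In $\tilde\be\bA-\Omega\tilde\be$, the terms independent of $z$ cancel by the first eigenvector relation. The remaining terms of order one cancel by the second. Therefore
\begin{equation}\label{start}
\tilde\be\bA-\Omega\tilde\be\in L\cC_1S^0,\qquad\cR(\Pi_k\tilde\be)\in L\cC_1S^0 .
\end{equation}

\medskip
\noindent\textbf{Step 3. Removal of the terms linear in $z$.}
Suppose that, for some $l\ge0$,
\begin{equation}\label{induction}
\cR(\bs)=\alpha_1\be_\pm+\alpha_2\be_\mp\quad\text{modulo }L^3\cC_2S^0,\qquad\alpha_1,\alpha_2\in L^{1-3l}\cC_{\rm lin}S^0,
\end{equation}
and that the frequency factors of $\bs$ and of all terms in \eqref{induction} are supported in $\supp\Pi_k$. By \eqref{start}, this holds for $l=0$ with $\bs=\Pi_k\tilde\be$.

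Since $q=\p_xu$, we have $\cJ^2z=(\p_x^2-1)z$. So \eqref{system} gives
\[
(\p_t\mp\p_x)(\cJ\pm\p_x)z=-z\quad\text{modulo }L^2\cC_2 .
\]
Let $\alpha_1'$ be obtained from $\alpha_1$ by replacing $z$ with $(\cJ\pm\p_x)z$, and let $\alpha_2'=\pm\alpha_2/(2i\omega)$. Then
\[
\alpha_1'\in L^{2-3l}\cC_{\rm lin}S^0,\qquad\alpha_2'\in L^{1-3l}\cC_{\rm lin}S^{-1},
\]
and $(\p_t\mp\p_x)\alpha_1'=-\alpha_1$ modulo $L^3\cC_2S^0$.

We now compute modulo $L^{-2-3l}\cC_{\rm lin}S^0+L^3\cC_2S^0$. In $\cR(\alpha_1'\tilde\be)$, the terms with $j=0$ in the two compositions sum to $\alpha_1'(\tilde\be\bA-\Omega\tilde\be)$. This lies in $L^3\cC_2S^0$ by \eqref{start}. Every other term that is at least quadratic in $z$ lies in the same class. What remains is
\[
\Big(\p_t\alpha_1'\mp i\sum_{1\le j<J}\frac{\omega^{(j)}}{j!}D^j\alpha_1'\Big)\be_\pm\equiv(\p_t\mp\p_x)\alpha_1'\,\be_\pm\equiv-\alpha_1\be_\pm,
\]
where we used $\omega'-1\in S^{-2}$. Since $\alpha_2'$ has order $-1$, we also have
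\[
\cR(\alpha_2'\be_\mp)\equiv\alpha_2'(\be_\mp\bA_0\mp i\omega\be_\mp)=-\alpha_2\be_\mp .
\]
Thus $\bs+\alpha_1'\tilde\be+\alpha_2'\be_\mp$ satisfies \eqref{induction} with $l+1$ in place of $l$. Each step adds at most $J+1$ derivatives to the coefficients.

\medskip
\noindent\textbf{Step 4. Conclusion.}
After $J$ steps we have a symbol $\bs$ with
\[
\bs-\Pi_k\be_\pm\in L^2\cC_1S^0,\qquad\cR(\bs)=\bs_2+\bs_3,\quad\bs_2\in L^3\cC_2S^0,\quad\bs_3\in L^{1-3J}\cC_{\rm lin}S^0 .
\]
All frequency factors are supported in $\supp\Pi_k$, where $\Pi_{k-1}=\Pi_1=1$. Set $\cU_\pm=\Op(\bs)V$ and $\cQ_\pm=\Op(\bs_2)V$. Then \eqref{good:eq} follows from \eqref{Veq}, \eqref{composition} and $L^{-J}\le\tau$. The bounds \eqref{good:Q} and \eqref{good:close} follow from \eqref{weighted}, from $|c|\ls\gamma^n$ for $c\in\cC_n$, from $\gamma\ls L\ve$, and from $\be_\pm-(\pm1,1)\in L^{-8}S^0$.
\end{proof}

\begin{thebibliography}{99}

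\bibitem{Alinhac01} S. Alinhac, {\it The null condition for quasilinear wave equations in two space dimensions I,} Invent. Math. \textbf{145} (2001), 597--618.

\bibitem{Bambusi03} D. Bambusi, {\it Birkhoff normal form for some nonlinear PDEs,} Comm. Math. Phys. \textbf{234} (2003), 253--285.

\bibitem{BG06} D. Bambusi, B. Gr\'ebert, {\it Birkhoff normal form for partial differential equations with tame modulus,} Duke Math. J. \textbf{135} (2006), 507--567.

\bibitem{Bourgain96} J. Bourgain, {\it Construction of approximative and almost periodic solutions of perturbed linear Schr\"odinger and wave equations,} Geom. Funct. Anal. \textbf{6} (1996), 201--230.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, {\it Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$,} Comm. Pure Appl. Math. \textbf{57} (2004), 987--1014.

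\bibitem{Delort97} J.-M. Delort, {\it Sur le temps d'existence pour l'\'equation de Klein-Gordon semi-lin\'eaire en dimension 1,} Bull. Soc. Math. France \textbf{125} (1997), 269--311.

\bibitem{Delort01} J.-M. Delort, {\it Existence globale et comportement asymptotique pour l'\'equation de Klein-Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1,} Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{34} (2001), 1--61.

\bibitem{Delort12} J.-M. Delort, {\it A quasi-linear Birkhoff normal forms method. Application to the quasi-linear Klein-Gordon equation on $\mathbb S^1$,} Ast\'erisque \textbf{341} (2012).

\bibitem{DF00} J.-M. Delort, D. Fang, {\it Almost global existence for solutions of semilinear Klein-Gordon equations with small weakly decaying Cauchy data,} Comm. Partial Differential Equations \textbf{25} (2000), 2119--2169.

\bibitem{GS94} B. Gustafsson, M. Sakai, {\it Properties of some balayage operators, with applications to quadrature domains and moving boundary problems,} Nonlinear Anal. \textbf{22} (1994), 1221--1245.

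\bibitem{HTY} F. Hou, F. Tao, H. Yin, {\it Almost global solutions of 1D nonlinear Klein-Gordon equations with small weakly decaying initial data,} arXiv:2309.16213.

\bibitem{HY} F. Hou, H. Yin, {\it Long time solutions of quasilinear Klein-Gordon equations with small weakly decaying initial data,} arXiv:2302.10384.

\bibitem{HIT} H. Huang, M. Ifrim, D. Tataru, {\it Enhanced lifespan bounds for 1D quasilinear Klein-Gordon flows,} arXiv:2602.08055.

\bibitem{IPT} M. Ifrim, B. Pineau, D. Tataru, {\it Rough global solutions for 3D gravity waves with nonlocalized data,} arXiv:2611.36584.

\bibitem{IT1} M. Ifrim, D. Tataru, {\it Global solutions for 1D cubic defocusing dispersive equations: Part I,} arXiv:2205.12212.

\bibitem{IT2} M. Ifrim, D. Tataru, {\it Long time solutions for 1D cubic dispersive equations, Part II: the focusing case,} arXiv:2210.17007.

\bibitem{IT3} M. Ifrim, D. Tataru, {\it Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schr\"odinger flow,} arXiv:2306.00570.

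\bibitem{IT4} M. Ifrim, D. Tataru, {\it Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations,} arXiv:2410.10052.

\bibitem{Kato75} T. Kato, {\it The Cauchy problem for quasi-linear symmetric hyperbolic systems,} Arch. Rational Mech. Anal. \textbf{58} (1975), 181--205.

\bibitem{KT99} M. Keel, T. Tao, {\it Small data blow-up for semilinear Klein-Gordon equations,} Amer. J. Math. \textbf{121} (1999), 629--669.

\bibitem{Klainerman85} S. Klainerman, {\it Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions,} Comm. Pure Appl. Math. \textbf{38} (1985), 631--641.

\bibitem{OTT96} T. Ozawa, K. Tsutaya, Y. Tsutsumi, {\it Global existence and asymptotic behavior of solutions for the Klein-Gordon equations with quadratic nonlinearity in two space dimensions,} Math. Z. \textbf{222} (1996), 341--362.

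\bibitem{PV} F. Planchon, L. Vega, {\it Bilinear virial identities and applications,} Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 261--290.

\bibitem{Shatah85} J. Shatah, {\it Normal forms and quadratic nonlinear Klein-Gordon equations,} Comm. Pure Appl. Math. \textbf{38} (1985), 685--696.

\bibitem{Stingo18} A. Stingo, {\it Global existence and asymptotics for quasi-linear one-dimensional Klein-Gordon equations with mildly decaying Cauchy data,} Bull. Soc. Math. France \textbf{146} (2018), 155--213.

\end{thebibliography}
\end{document}
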